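\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\dimH}{\dim_{\mathrm H}}

\title{Similarity Classes of Point Configurations in Thin Planar Sets}
\author{Claude}
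\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E\subset\R^2$ be a Borel set and let $k\geq3$. We show that the
similarity classes of $(k+1)$-point configurations in $E$ form a set of
positive Lebesgue measure whenever
\[
\dimH(E)>2-\frac2k .
\]
This threshold is sharp. For triangles we lower the sufficient dimension
from $4/3$, due to Greenleaf, Iosevich, Liu, and Palsson, to $5/4$.

Both results come from an $L^p$ estimate for the convolution of a Frostman
measure with its rotated and dilated copies. We find the optimal range of
$p$, apart from the endpoint, for every Frostman exponent in $(1,2)$. The
proof combines a sum-product estimate in $\C$ with a continuous version of
a density inequality of Mann, applied to sets of scales.
\end{abstract}

\maketitle

\section{Introduction}

Identify $\R^2$ with $\C$ and let $k\geq2$. The \emph{shape} of a tuple
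$(x_0,\ldots,x_k)$ with $x_0\neq x_1$ is
\[
\left(\frac{x_2-x_0}{x_1-x_0},\ldots,\frac{x_k-x_0}{x_1-x_0}\right)
\in\C^{k-1}.
\]
Two tuples have the same shape exactly when an orientation-preserving
similarity carries one to the other. For a Borel set $E\subset\C$, let
$S_k(E)$ be the set of shapes of tuples from $E$. It is analytic, and
therefore measurable. Allowing reflections or relabelings identifies only
finitely many shapes at a time, so it does not affect whether this set is
null.

Falconer \cite{Falconer} asked how large $\dimH(E)$ must be for the
distances in $E$ to have positive measure. A proof that the planar
threshold is $1$ was recently released by OpenAI \cite{OpenAI}. Greenleaf,
Iosevich, Liu, and Palsson \cite{GILP} took up the corresponding question
for configurations modulo congruence and modulo similarity. For $S_k(E)$,
their method requires dimension greater than $2-\frac2{k+1}$, whereas
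lattice examples only exclude dimensions below $2-\frac2k$. We close this
gap for every $k\geq3$ and narrow it for $k=2$.

\begin{theorem}[Shapes of planar configurations]\label{thm:main}
Let $k\geq2$, and let $E\subset\C$ be a Borel set with
\[
\dimH(E)>\max\left\{2-\frac2k,\frac54\right\}.
\]
Then $\mathcal L^{2k-2}(S_k(E))>0$.
\end{theorem}

Write $s_k$ for the infimum of the numbers $s$ such that $\dimH(E)>s$
forces $\mathcal L^{2k-2}(S_k(E))>0$. Together with the example in
Proposition~\ref{prop:lattice}, the theorem gives the following.

\begin{corollary}[The critical dimension]\label{cor:threshold}
We have $s_k=2-\frac2k$ for every $k\geq3$, and $1\leq s_2\leq\frac54$.
\end{corollary}

In particular, the critical dimension for quadrilaterals is $4/3$. We do
not determine the critical dimension for triangles.

Theorem~\ref{thm:main} is deduced from an integrability estimate. A
compactly supported finite measure $\mu$ is \emph{$s$-Frostman} if
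$\mu(B(x,r))\leq Cr^s$ for all discs. For $Z\in\C$, let $\nu_Z$ be the
image of $\mu\times\mu$ under $(X,Y)\mapsto Y-ZX$. Put
\[
q(s)=\begin{cases}
\dfrac1{3-2s},&1<s\leq\frac43,\\[8pt]
\dfrac2{2-s},&\frac43\leq s<2.
\end{cases}
\]
For $q>0$, the condition $q<q(s)$ is equivalent to the pair of inequalities
\begin{equation}\label{eq:q}
q(3-2s)<1,\qquad q(2-s)<2.
\end{equation}

\begin{theorem}[Integrability of convolutions]\label{thm:Lp}
Let $1<s<2$, let $\mu$ be an $s$-Frostman measure on $\C$, and let
$K\subset\C\setminus\{0\}$ be compact. If $1\leq q<q(s)$, then $\nu_Z$ has
a density for almost every $Z$, and
\begin{equation}\label{eq:Lp}
\int_K\|\nu_Z\|_{L^{q+1}(\C)}^{q+1}\,dZ<\infty .
\end{equation}
\end{theorem}

Proposition~\ref{prop:sharp} shows that \eqref{eq:Lp} can fail for every
$q>q(s)$. The two branches of $q(s)$ come from parallel lines and from
lattices. Thus $5/4$ is the exact limit of this approach to triangles.

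\subsection{Earlier Results}
Greenleaf, Iosevich, Liu, and Palsson \cite{GILP} showed that
\eqref{eq:Lp} with $q=k$ implies positive measure of the set of similarity
classes. They verified this condition by combining $L^2$ and $L^\infty$
bounds. Their theorems are stated for $k$-simplices in $\R^d$ with
$k\leq d$, and give the threshold $dk/(k+1)$, which is $4/3$ for planar
triangles. In the plane the same argument works for every $k$ and gives
$2-\frac2{k+1}$. We know of no earlier improvement of these planar
exponents. For congruence classes of planar configurations with many
points, Chatzikonstantinou, Iosevich, Mkrtchyan, and Pakianathan
\cite{CIMP} placed the threshold between $2-\frac1k$ and $2-\frac1{k+1}$.

For finite sets, the problem is governed by incidences between the points
of $E\times E$ and complex lines in $\C^2$. Solymosi and Tardos
\cite{ST} bounded the number of similarities that map many points of a set
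into the set. See also Rudnev \cite{Rudnev}, who obtains the lower bound
$cN^2/\log N$ for the number of triangle shapes determined by $N$ points.

For real lines there is a sharp discretized incidence theory, developed by
Orponen and Shmerkin \cite{OS}, Ren and Wang \cite{RW}, Demeter and Wang
\cite{DW}, and Wang and Wu \cite{WW}. Integrability of orthogonal
projections of Frostman measures was studied by D\k{a}browski, Orponen, and
Villa \cite{DOV}. The real incidence estimates do not carry over unchanged
to complex lines, because $\C$ contains the subfield $\R$. That subfield is
responsible for the first branch of $q(s)$.

\subsection{Discussion of the method}
If $\nu_Z$ is too large too often, there is a random point $(X,Y)$ on a
random complex line $Y=ZX+W$ such that the point and the line share
unusually little information. We index the scale $\delta^x$ by its exponent
$x$. Let $\beta(x)$ be the rate at which the point branches along the line,
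let $\gamma(z)$ be the rate at which the line branches around the point,
and let $\alpha(y)$ be the rate at which shared information accumulates.
Perturbing $X$ at scale $\delta^x$ and $Z$ at scale $\delta^z$ has a joint
effect at scale $\delta^{x+z}$. This leads to the inequality
\[
\alpha(x+z)\geq\min\{2,\beta(x)+\gamma(z)\},
\]
which holds when both rates are positive and one of them exceeds $1$. We
then choose an extremal range of scales. There the two conditions in
\eqref{eq:q} become density conditions of Schnirelmann type, and a version
of Mann's inequality \cite{Mann} shows that they are incompatible.

Several ingredients are adapted from earlier work. Three-parameter
branching functions of point-line pairs appear in Cohen, Pohoata, and
Zakharov \cite{CPZ}; see also \cite{CSWZ}. The passage from incidences to
a local sum-product problem, and from radial projections to a sharp
sum-product bound, follows the strategy of \cite{OS}. The bootstrapping in
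Proposition~\ref{prop:cost} is that of Orponen, Shmerkin, and Wang
\cite{OSW}. Our two ways of shortening the range of scales correspond to
the two inductive steps in \cite{WW}. We prove the complex statements that
we need, quoting only standard facts from additive combinatorics and
geometric measure theory.

Sections~\ref{sec:entropy} and~\ref{sec:additive} contain the entropy
formalism and the additive input. Section~\ref{sec:local} reduces
incidences to local models, which are analyzed in Section~\ref{sec:cost}.
The theorems are proved in Section~\ref{sec:proof}, and
Section~\ref{sec:examples} gives the examples.

\section{Entropy preliminaries}\label{sec:entropy}

The parameter $\delta$ runs through a sequence tending to $0$. Sets and
random variables may depend on $\delta$, and we pass to subsequences
without comment so that all limits exist. We write $A\lessapprox B$ for
$A\leq\delta^{-o(1)}B$, uniformly in the variables involved, and
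$A\approx B$ if also $B\lessapprox A$. The symbol $\lesssim$ hides a
constant. An event is \emph{large} if its probability is $\gtrapprox1$.

For a random variable $U$ with $\delta^{-O(1)}$ values, $H(U)$ denotes the
limit of its Shannon entropy divided by $\log(1/\delta)$. We put
$H(V\mid U)=H(U,V)-H(U)$. We say that $U$ \emph{determines} $V$ if each
value of $U$ is compatible with $\lessapprox1$ values of $V$, and write
$U\sim V$ if each determines the other. The usual entropy inequalities hold
with this meaning of ``determines.''

For $X\in\C$ and $t\geq0$, let $X_t$ be the center of the dyadic square
containing $X$ whose side lies in $(\delta^t/2,\delta^t]$. Points of $\C^2$
are rounded coordinatewise. If $|X|\lessapprox1$, then $H(X_0)=0$ and
$H(X_{t'}\mid X_t)\leq2(t'-t)$ for $t\leq t'$.

\begin{definition}[Uniform variables]
A random variable $U$ is \emph{uniform} if, for some $h\geq0$, it takes
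$\lessapprox\delta^{-h}$ values, each with probability
$\lessapprox\delta^h$. Necessarily $h=H(U)$.
\end{definition}

Uniformity is preserved by $\sim$. In the parametrized families used below,
two variables whose parameters differ by $\varepsilon$ determine each other
up to $\delta^{-O(\varepsilon)-o(1)}$ choices. Uniformity for rational
parameters therefore implies uniformity for all parameters, with a common
$o(1)$, and the entropy is Lipschitz in the parameters.

\begin{lemma}\label{lem:uniform}
\leavevmode
\begin{enumerate}
\item[(a)] If $U$ is uniform under $\PP$, it is uniform with the same
entropy under every probability measure $\mathbb Q\lessapprox\PP$.
\item[(b)] Countably many variables can be made uniform by conditioning on
a single large event.
\item[(c)] Suppose that $U$ and $(U,V)$ are uniform. Outside a set of
probability $o(1)$, each value of $U$ has probability
$\approx\delta^{H(U)}$, and conditionally on that value $V$ is uniform with
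entropy $H(V\mid U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For one variable, (b) follows by discarding values
of negligible total probability and sorting the others into
$O(\log(1/\delta))$ dyadic classes. Treat the variables in turn, using (a),
and let the number treated tend to infinity slowly.

For (c), the values of probability less than $\delta^{H(U)+\eta}$ have
total probability $o(1)$ if $\eta\to0$ slowly. The expected number of
values of $V$ compatible with $U$ is $\lessapprox\delta^{H(U)-H(U,V)}$, and
Markov's inequality finishes the proof.
\end{proof}

We also use a standard consequence of Plancherel's theorem. For a
probability measure $\kappa$ on $\R^d$,
\begin{equation}\label{eq:collision}
r^d\int_{|\xi|\leq1/r}|\widehat\kappa(\xi)|^2\,d\xi
\asymp(\kappa\times\kappa)\{(x,x'):|x-x'|\leq r\}.
\end{equation}

\section{Additive input}\label{sec:additive}

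Let $|A|_r$ be the $r$-covering number of $A\subset\C$. For
$\Theta\subset\C$, let $\langle\Theta\rangle_m$ be the set of signed sums
of at most $m$ products, each of at most $m$ elements of $\Theta$.

\begin{lemma}[Sumset calculus]\label{lem:sumset}
The following hold for bounded subsets of $\C$.
\begin{enumerate}
\item[(a)] Let $A,A'$ be $\gtrapprox\delta$-separated sets with
$\lessapprox N$ points. Suppose that $\gtrapprox N^2$ pairs in $A\times A'$
have their sum in a set of $\delta$-covering number $\lessapprox N$. Then
there are subsets $A_0\subset A$ and $A_0'\subset A'$ with $\gtrapprox N$
points such that $|A_0+A_0'|_\delta\lessapprox N$.
\item[(b)] $|A+A''|_\delta|A'|_\delta\lesssim|A+A'|_\delta|A'+A''|_\delta$.
\item[(c)] Suppose that $|\tau|\lessapprox1$ and
$|A+\tau A|_\delta\lessapprox|A|_\delta$ for all $\tau\in\Theta\cup\{1\}$.
For fixed $m,n$ and all $\tau_1,\ldots,\tau_n\in\langle\Theta\rangle_m$,
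\[
|A+A+\tau_1A+\cdots+\tau_nA|_\delta\lessapprox|A|_\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After rounding to $\delta\mathbb Z[i]$, parts (a) and (b) are the
Balog--Szemer\'edi--Gowers theorem and the Ruzsa triangle inequality for
sums; see \cite[Chapters 2 and 6]{TV}. By Ruzsa's covering lemma, $\tau A$
is covered by $\lessapprox1$ translates of $A-A+B(0,\delta)$ when
$\tau\in\Theta$. Iterating, the set in (c) is covered by $\lessapprox1$
translates of $lA-lA+B(0,\delta)$, where $lA$ is the $l$-fold sumset and
$l=l(m,n)$. Now apply the Pl\"unnecke--Ruzsa inequality.
\end{proof}

The next lemma produces a line segment in the ring generated by a set of
positive dimension. Statements of this kind are due to Bourgain
\cite{Bourgain} over $\R$ and to Bourgain and Gamburd \cite{BG} over $\C$.
We give a short proof by discretizing the argument of Edgar and Miller
\cite{EM}.

\begin{lemma}[A segment in the generated ring]\label{lem:segment}
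Let $\beta>0$. Suppose that $|\tau|\lessapprox1$ on $\Theta$, and that
$\Theta$ carries a probability measure $\kappa$ with
$\kappa(B(z,r))\lessapprox r^\beta$ for $r\geq\delta$. Then there are
constants $m$ and $0<a\leq1/9$, and $\zeta\in\C$ with
$\delta^a\lesssim|\zeta|\lessapprox1$, such that every point of
$[0,1]\zeta$ lies within $3\delta^{2a}$ of $\langle\Theta\rangle_m$.
\end{lemma}

\begin{proof}
Call $(n,a)$ \emph{attainable} if, along a subsequence, there are a
constant $m$ and a linear form $\varphi(x)=\sum_{j\leq n}v_jx_j$ with
$|v_j|\leq1$ such that every $z$ with $|z|\leq\delta^a$ is at distance
$\lessapprox\delta$ from $\varphi(\langle\Theta\rangle_m^n)$. Here the
exponent $n$ denotes a Cartesian power.

We first show that $(n,a)$ is attainable whenever $n\beta>3$ and $a>0$. By
\eqref{eq:collision},
\[
\int_{|v|\leq1}|\widehat\kappa(\bar v\xi)|^2\,dv
\lessapprox\max\{(1+|\xi|)^{-1},\delta\}^\beta .
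\]
Let $\psi$ be a smooth probability density supported in $B(0,1)$ with
$\widehat\psi\geq0$. By averaging, we can choose $v_1,\ldots,v_n$ so that
$\widehat g(\xi)=\widehat\psi(\delta\xi)\prod_j|\widehat\kappa(\bar v_j\xi)|^2$
satisfies $\int|\xi|\,\widehat g(\xi)\,d\xi\lessapprox1$. Then $g$ is a
probability density with Lipschitz constant $\lessapprox1$, supported within
$\delta$ of $\varphi((\Theta-\Theta)^n)$. It is largest at the origin, so
$g(0)\gtrapprox1$. Hence $g>0$ on $\{|z|\leq\delta^a\}$, as required.

Let $n$ be minimal such that $(n,a)$ is attainable with $a=3^{-n-1}$.
Clearly $n\geq1$. For $t\in[0,1]$, choose
$f(t)\in\langle\Theta\rangle_m^n$ with
$|\varphi(f(t))-t\delta^a|\lessapprox\delta$. Every vector
$d=f(t+t')-f(t)-f(t')$ satisfies $|\varphi(d)|\lessapprox\delta$. Suppose
that for infinitely many $\delta$ one such vector has a coordinate, say
$d_n$, of modulus at least $\delta^{2a}$. The identity
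\[
\sum_{j<n}v_j(d_nx_j-x_nd_j)=d_n\varphi(x)-x_n\varphi(d)
\]
then shows that $(n-1,3a)$ is attainable, contrary to minimality. Thus
$\|d\|_\infty\leq\delta^{2a}$ for all these vectors.

Let $M=\sup_t\|f(t)-tf(1)\|_\infty$. Comparing $t$ with $2t$ bounds this
deviation by $(M+\delta^{2a})/2$ for $t\leq1/2$. Comparing $t$ with $1-t$
then bounds it by $(M+3\delta^{2a})/2$ for all $t$. Hence
$M\leq3\delta^{2a}$. Since $|\varphi(f(1))|\geq\delta^a/2$, we may take
$\zeta$ to be a coordinate of $f(1)$ of largest modulus.
\end{proof}

\section{Local models for point-line incidences}\label{sec:local}

\subsection{Local models}
A local model is a point $(b,u)$ on a line of slope $c$ and intercept $w$.
The slope is essentially independent of the point, and the abscissa is
essentially independent of the line.

\begin{definition}[Local model]\label{def:model}
Let $\beta,\gamma\in[0,2]$. A \emph{$(\beta,\gamma)$-model} consists of
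complex random variables $b,c,u$ and $w=u-bc$, with $|b|,|c|\leq1$ and
$|u|,|w|\leq2$, such that:
\begin{enumerate}
\item[(i)] the variables $b_t,c_t$ for $0\leq t\leq1$, as well as
$(b_1,u_1)$, $(c_1,w_1)$, and $(b_1,c_1,u_1)$, are uniform;
\item[(ii)] $H(b_{t'}\mid b_t)\geq\beta(t'-t)$ and
$H(c_{t'}\mid c_t)\geq\gamma(t'-t)$ for $0\leq t\leq t'\leq1$;
\item[(iii)] $H(b_1,c_1,u_1)=H(b_1,u_1)+H(c_1)=H(c_1,w_1)+H(b_1)$.
\end{enumerate}
Its \emph{cost} is $H(u_1\mid b_1)=H(w_1\mid c_1)$. Let
$\cA(\beta,\gamma)$ be the infimum of the costs of all
$(\beta,\gamma)$-models.
\end{definition}

Taking $b,c,u$ independent and equidistributed in the unit disc shows that
$\cA\leq2$. The function $\cA$ is nondecreasing in each variable.

\begin{lemma}\label{lem:diagonal}
For each $j$, suppose we are given variables as in
Definition~\ref{def:model}, except that (i) and (ii) are required only for
$t,t'\in j^{-1}\mathbb Z$, and (ii) and (iii) only up to an error
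$\varepsilon_j\to0$. Then some $(\beta,\gamma)$-model has cost equal to the
lower limit, as $j\to\infty$, of the quantities $H(u_1\mid b_1)$. In
particular, the infimum defining $\cA$ is attained, and $\cA$ is lower
semicontinuous.
\end{lemma}

\begin{proof}
Pass to a subsequence of $j$ that realizes the lower limit and along which
all the entropies converge. This is possible because they are bounded and
$2$-Lipschitz in $t$. From the $j$th sequence select one term for which
$\delta$ and the finitely many $o(1)$ exponents in (i) are below $1/j$. The
selected terms form the required model.
\end{proof}

\subsection{Flags and their entropy}
A \emph{flag} is a triple of complex random variables $X,Y,Z$ of modulus
$\lessapprox1$. We put $W=Y-ZX$ and regard $p=(X,Y)$ as a point on the line
$\ell=(Z,W)$. For $x,y,z\in[0,1]$ with $y\leq x+z$, set
\[
F(x,y,z)=\bigl(X_x,\ Z_z,\ (Y-Z_zX)_y\bigr),
\qquad T(x,z)=F(x,x+z,z).
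\]
The flag is \emph{uniform} if all the variables $F(x,y,z)$ are uniform. For
$z'\leq z$ we have
\begin{equation}\label{eq:shear}
Y-Z_{z'}X=(Y-Z_zX)+(Z_z-Z_{z'})X_{x'}+O(\delta^{x'+z'}).
\end{equation}
Hence $F(x,y,z)$ determines $F(x',y',z')$ whenever both are defined and
$x'\leq x$, $y'\leq y$, $z'\leq z$. Also
\[
p_x\sim T(x,0),\quad \ell_y\sim T(0,y),\quad
(p_1,Z_z)\sim F(1,1,z),\quad(\ell_y,X_x)\sim F(x,y,y).
\]

Fix a uniform flag. Define
\[
P(x)=H(p_x),\qquad G(z)=H(Z_z\mid p_1),\qquad\gamma=G'\in[0,2].
\]
For $x\leq x'\leq y$, let $e_y[x,x']=H(X_{x'}\mid T(x,y-x'))$. Let $L(x,y)$
be the infimum of $\sum_ie_y[x_i,x_{i+1}]$ over all partitions of $[x,y]$.

\begin{lemma}\label{lem:L}
\leavevmode
\begin{enumerate}
\item[(a)] The partition sums converge to $L(x,y)$ as the mesh tends to
$0$, and $L$ is upper semicontinuous.
\item[(b)] There are functions $\beta_y:[0,y]\to[0,2]$ with
$L(x,y)=\int_x^y\beta_y$ and $\int_x^{x'}\beta_y\leq e_y[x,x']$. If
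$y'\leq y$, then $\beta_{y'}\geq\beta_y$ almost everywhere on $[0,y']$.
\item[(c)] $L(0,y)\geq H(p_y\mid\ell_y)$.
\item[(d)] If $|Z|\gtrapprox1$, then
$L(x,y)\leq\min\{H(X_y\mid X_x),H(Y_y\mid Y_x)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain rule and the monotonicity of $T$ give
$e_y[x,x'']\geq e_y[x,x']+e_y[x',x'']$. Thus partition sums decrease under
refinement. Since $0\leq e_y[x,x']\leq2(x'-x)$, inserting $n$ points into a
partition of mesh $h$ changes its sum by at most $2nh$. This proves the
convergence in (a). It also exhibits $L$ as the infimum of the sums over
equal partitions, each of which is continuous in $(x,y)$.

For fixed $y$, the infimum over partitions of $[x,x']$ is an additive
function of the interval, and it lies between $0$ and $e_y[x,x']$. It is
nonincreasing in $y$. This gives (b).

The pair $(\ell_y,X_x)$ determines $T(x,y-x')$. Hence each partition sum
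for $[0,y]$ is at least $H(X_y\mid\ell_y)=H(p_y\mid\ell_y)$, which is (c).

The first bound in (d) is clear. If $y-x'\geq x'-x>0$, then $T(x,y-x')$ and
$Y_{x'}$ together determine $X_{x'}$, so
$e_y[x,x']\leq H(Y_{x'}\mid Y_x)$. This applies to every interval of an
equal partition except the last, whose contribution tends to $0$.
\end{proof}

\begin{proposition}[Interaction of scales]\label{prop:scales}
Fix a uniform flag and $0\leq x_0<y_0\leq1$, and put
$J(y)=P(y)-L(x_0,y)$. There is a measurable function
$\alpha:[x_0,y_0]\to[0,2]$ such that
\begin{equation}\label{eq:alpha-upper}
\int_y^{y_0}\alpha\leq J(y_0)-J(y)
\end{equation}
for a dense set of $y\in[x_0,y_0]$ that includes $x_0$, and
\begin{equation}\label{eq:alpha-lower}
\alpha(x+z)\geq\cA(\beta_{y_0}(x),\gamma(z))
\end{equation}
for almost every $(x,z)$ with $x>x_0$, $z>0$, and $x+z<y_0$.
\end{proposition}

\begin{proof}
Let $h=2^{-j}(y_0-x_0)$. A \emph{grid point} is a pair
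$(x,z)\in(x_0+h\mathbb Z_{\geq0})\times h\mathbb Z_{\geq0}$ with
$y:=x+z\leq y_0-h$. At such a point put $T=T(x,z)$ and
\[
b=\frac{X-X_x}{\delta^x},\qquad c=\frac{Z-Z_z}{\delta^z},\qquad
u=\frac{(Y-Z_zX)-(Y-Z_zX)_y}{\delta^y},\qquad w=u-bc.
\]
Then
\[
Y-Z_{z+h}X=(Y-Z_zX)_y-(Z_{z+h}-Z_z)X_x+\delta^y\bigl(w+O(\delta^h)\bigr).
\]
Together with \eqref{eq:shear}, this gives, for $0\leq t\leq h$,
\begin{equation}\label{eq:dictionary}
\begin{gathered}
(T,b_t)\sim F(x+t,y,z),\qquad (T,c_t)\sim F(x,y,z+t),\\
(T,b_h,u_h)\sim T(x+h,z),\qquad (T,c_h,w_h)\sim T(x,z+h),\\
(T,b_h,c_h,u_h)\sim F(x+h,y+h,z+h).
\end{gathered}
\end{equation}
Define the nonnegative quantities
\begin{align*}
\mathsf a(x,z)&=H(u_h\mid b_h,T)=H(F(x+h,y+h,z))-H(F(x+h,y,z)),\\
d_1(x,z)&=H(Z_{z+h}\mid T(x,z))-H(Z_{z+h}\mid T(x+h,z)),\\
d_2(x,z)&=H(X_{x+h}\mid T(x,z))-H(X_{x+h}\mid T(x,z+h)).
\end{align*}
By \eqref{eq:dictionary} and the chain rule,
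\begin{equation}\label{eq:defects}
\begin{aligned}
H(b_h,c_h,u_h\mid T)&=H(b_h,u_h\mid T)+H(c_h\mid T)-d_1\\
&=H(c_h,w_h\mid T)+H(b_h\mid T)-d_2.
\end{aligned}
\end{equation}

We first prove \eqref{eq:alpha-upper}. For $x>x_0$, \eqref{eq:dictionary}
shows that $H(w_h\mid c_h,T)=\mathsf a(x-h,z+h)$. Thus \eqref{eq:defects}
gives $\mathsf a(x-h,z+h)\leq\mathsf a(x,z)+d_2(x,z)$. Iterating,
\[
\max_{x+z=y}\mathsf a(x,z)\leq\mathsf a(y,0)+D(y),
\qquad D(y):=\sum_{x+z=y}d_2(x,z).
\]
The partition sum of mesh $h$ for $L(x_0,y)$ is
\[
L_h(y)=\sum_{x+z=y-h}H(X_{x+h}\mid T(x,z)).
\]
With the convention $D(x_0-h)=0$, we have
\begin{align*}
L_h(y+h)-L_h(y)&=H(X_{y+h}\mid p_y)-D(y-h),\\
P(y+h)-P(y)&=H(X_{y+h}\mid p_y)+\mathsf a(y,0).
\end{align*}
So $J_h=P-L_h$ satisfies $J_h(y+h)-J_h(y)=\mathsf a(y,0)+D(y-h)$.

Let $\alpha_j$ equal $h^{-1}\max_{x+z=y}\mathsf a(x,z)\in[0,2]$ on
$[y,y+h)$. Sum the preceding bounds, and estimate the last interval
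trivially. For $y\in x_0+h\mathbb Z$ in $[x_0,y_0]$, this gives
\[
\int_y^{y_0}\alpha_j\leq J_h(y_0)-J_h(y)+2h.
\]
Let $\alpha$ be a weak-$*$ subsequential limit of the $\alpha_j$. By
Lemma~\ref{lem:L}(a), \eqref{eq:alpha-upper} holds at every dyadic division
point of $[x_0,y_0]$.

We turn to \eqref{eq:alpha-lower}. For fixed $z$, the sum of $d_1$ over $x$
telescopes and is at most $2h$. The same holds for the sum of $d_2$ over
$z$. Hence the sum of $d_1+d_2$ over the whole grid is at most $4$. For a
general point $(x,z)$, let $(\bar x,\bar z)$ be the grid point obtained by
rounding down. The function $h^{-1}(d_1+d_2)(\bar x,\bar z)$ has integral
at most $4h$, which is summable in $j$. It therefore tends to $0$ almost
everywhere.

Fix a point $(x,z)$ where this happens, such that $x$ and $z$ are Lebesgue
points of $\beta_{y_0}$ and $\gamma$. Consider the variables $b,c,u$ at
$(\bar x,\bar z)$. For $0\leq t\leq t'\leq h$, conditioning on more
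information gives
\begin{align*}
H(b_{t'}\mid b_t,T)&\geq e_{y_0}[\bar x+t,\bar x+t']
\geq\beta_{y_0}(x)(t'-t)-o(h),\\
H(c_{t'}\mid c_t,T)&\geq G(\bar z+t')-G(\bar z+t)
\geq\gamma(z)(t'-t)-o(h).
\end{align*}
Condition on a typical value of $T$, using \eqref{eq:dictionary} and
Lemma~\ref{lem:uniform}(c), and take $\delta^h$ as the new small parameter.
This divides all entropies by $h$. By \eqref{eq:defects},
Lemma~\ref{lem:diagonal} applies and gives
\[
\liminf_{j\to\infty}\alpha_j(\bar x+\bar z)
\geq\liminf_{j\to\infty}h^{-1}\mathsf a(\bar x,\bar z)
\geq\cA(\beta_{y_0}(x),\gamma(z)).
\]
Along the chosen subsequence, $\alpha_j(\bar x+\bar z)$ converges weakly to
$\alpha(x+z)$ as a function of $(x,z)$. Fatou's lemma, applied against
nonnegative continuous test functions, proves \eqref{eq:alpha-lower}.
\end{proof}

\begin{corollary}\label{cor:frostman}
If a uniform flag satisfies $G(z)\geq\sigma z$ for all $z$, then for each
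$y$,
\[
P'(x)-\beta_y(x)\geq\cA(\beta_y(x),\sigma)
\quad\text{for almost every }x\in[0,y].
\]
\end{corollary}

\begin{proof}
Apply the proposition with any $x_0<y_0\leq y$. The set
$\{\gamma\geq\sigma\}$ has positive measure in every neighborhood of $0$.
Choose $z_n\to0$ in this set such that \eqref{eq:alpha-lower} holds for
almost every $x$ when $z=z_n$. Continuity of translation in $L^1$ gives
$\alpha\geq\cA(\beta_{y_0},\sigma)$ almost everywhere. Since
$\beta_{y_0}\geq\beta_y$, \eqref{eq:alpha-upper} yields
\[
\int_{x_0}^{y_0}\cA(\beta_y,\sigma)\leq\int_{x_0}^{y_0}(P'-\beta_y).
\]
The interval $[x_0,y_0]\subset[0,y]$ was arbitrary.
\end{proof}

\section{The cost of a local model}\label{sec:cost}

We begin by restating a model of cost $\alpha$ in terms of finite sets. Let
$\cU_b$ be the set of values of $u_1$ compatible with $b_1=b$, and let
$\cW_c$ be the set of values of $w_1$ compatible with $c_1=c$. Let $\cB$
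and $\cC$ be the sets of typical values of $b_1$ and $c_1$ supplied by
Lemma~\ref{lem:uniform}(c). Let $\Omega$ be the set of values $(b,c,u)$ of
$(b_1,c_1,u_1)$ with $b\in\cB$ and $c\in\cC$. For $b\in\cB$ and $c\in\cC$,
\begin{equation}\label{eq:counting}
|\cU_b|,|\cW_c|\lessapprox\delta^{-\alpha},\qquad
|\Omega|\gtrapprox|\cB||\cC|\delta^{-\alpha}.
\end{equation}
For each $(b,c,u)\in\Omega$, the point $u-bc$ lies within $O(\delta)$ of
$\cW_c$.

By Lemma~\ref{lem:uniform}(a), the variables $b_t$ and $c_t$ remain
uniform, with the same entropies, under the normalized counting measures on
$\cB$ and $\cC$. In particular, these measures give a disc of radius
$r\geq\delta$ mass $\lessapprox r^\beta$ and $\lessapprox r^\gamma$,
respectively.

\begin{lemma}[A strict gain]\label{lem:gain}
If $\beta>0$ and $1<\gamma<2$, then $\cA(\beta,\gamma)>\gamma$.
\end{lemma}

\begin{proof}
Otherwise there is a model of cost $\alpha\leq\gamma$. By
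\eqref{eq:counting} and Cauchy--Schwarz, there are
$\gtrapprox|\cB|^2|\cC|\delta^{-\alpha}$ pairs
$(b,c,u),(b',c,u')\in\Omega$ with
\[
u'=u+(b'-b)c+O(\delta).
\]
Each $(b,b')$ contributes $\lessapprox|\cC|\delta^{-\alpha}$ pairs. We may
therefore fix $b$ so that $\gtrapprox|\cB|$ values of $\tau=b'-b$ each
contribute $\gtrapprox|\cC|\delta^{-\alpha}$ pairs. Since $\beta>0$, we may
also require $|\tau|\approx1$. Then $(u,u')$ determines $c$, and hence
\[
\delta^{-\gamma}\lessapprox|\cC|\lessapprox|\cU_b|\lessapprox\delta^{-\alpha}.
\]
It follows that $\alpha=\gamma=H(c_1)$. By (ii), $H(c_t)=\gamma t$ for all
$t$. Put $N=\delta^{-\gamma}$.

For each $\tau$, Lemma~\ref{lem:sumset}(a) gives $U^\tau\subset\cU_b$ and
$C^\tau\subset\cC$ of size $\approx N$ with
$|U^\tau+\tau C^\tau|_\delta\lessapprox N$. Apply Cauchy--Schwarz to the
sets $U^\tau\times C^\tau$. We find $\tau_0$ such that, for
$\gtrapprox|\cB|$ values of $\tau$, both $U^\tau\cap U^{\tau_0}$ and
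$C^\tau\cap C^{\tau_0}$ have size $\approx N$.

Let $A=C^{\tau_0}$. Lemma~\ref{lem:sumset}(b) gives
$|A+A|_\delta\lessapprox N$. In the list
\[
\tau_0A,\qquad U^\tau\cap U^{\tau_0},\qquad\tau(C^\tau\cap A),\qquad\tau A,
\]
each set, and each sum of two consecutive sets, has $\delta$-covering
number $\approx N$. Two more applications of the same lemma give
$|A+(\tau/\tau_0)A|_\delta\lessapprox N$.

The set $\Theta$ of these ratios $\tau/\tau_0$ satisfies the hypotheses of
Lemma~\ref{lem:segment}. Take $m,a,\zeta$ from that lemma, and put
$r=\delta^a$ and $R=|\zeta|$. The normalized counting measure $\kappa$ on
$A$ gives a strip of width $r'\geq\delta$ mass
$\lessapprox(r')^{\gamma-1}$. By \eqref{eq:collision} in one dimension,
\[
\int_0^1|\widehat\kappa(t\xi)|^2\,dt\lessapprox(1+|\xi|)^{1-\gamma}
\qquad(|\xi|\leq1/r).
\]
Fix $n>2/(\gamma-1)$. By averaging, there are $t_1,\ldots,t_n\in[0,1]$ with
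\[
\int_{|\xi|\leq1/r}\prod_j|\widehat\kappa(t_j\xi)|^2\,d\xi\lessapprox1.
\]
Now \eqref{eq:collision} gives $|t_1A+\cdots+t_nA|_r\gtrapprox r^{-2}$.
Choose $\tau_j\in\langle\Theta\rangle_m$ with $\tau_j=t_j\zeta+O(rR)$. The
set $S=\tau_1A+\cdots+\tau_nA$ has diameter $O(R)$, and
$|S|_{rR}\gtrapprox r^{-2}$.

Since $H(c_t)=\gamma t$, the set $A$ contains $\gtrapprox R^{-\gamma}$
points that are $R$-separated. For the same reason, some disc of radius
$rR$ contains $\gtrapprox(rR)^\gamma N$ points of $A$. Combining the three
ranges of scales,
\[
|A+S+A|_\delta\gtrapprox R^{-\gamma}\,r^{-2}\,(rR)^\gamma N=r^{\gamma-2}N.
\]
This contradicts Lemma~\ref{lem:sumset}(c), because $\gamma<2$.
\end{proof}

\begin{proposition}[Lower bounds for the cost]\label{prop:cost}
Let $\beta,\gamma>0$. Then $\cA(\beta,\gamma)\geq\max\{\beta,\gamma\}$. If
moreover $\max\{\beta,\gamma\}>1$, then
\[
\cA(\beta,\gamma)\geq\min\{2,\beta+\gamma\}.
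\]
\end{proposition}

\begin{proof}
Take a model of cost $\alpha$. In this proof $b$, $c$, and their decorated
copies are independent and equidistributed on $\cB$ and $\cC$.

\emph{Step 1: a large set of frequencies.}
Let $\psi\geq0$ be a nonzero Schwartz function with $\widehat\psi$
supported in the unit disc. Set
\[
f_b(x)=\sum_{u\in\cU_b}\psi\Big(\frac{x-u}\delta\Big),\qquad
g_c(x)=\sum_{w\in\cW_c}\psi\Big(\frac{x-w}\delta\Big),\qquad
V=\delta^{2-\alpha}.
\]
These functions are bounded and have integral $\lessapprox V$. The
autocorrelation of $\psi$ is everywhere positive, since $\psi$ is real
analytic. Thus \eqref{eq:counting} gives
$\EE\int f_b(x)g_c(x-bc)\,dx\gtrapprox V$. Put
\[
M(\xi)=\bigl(\EE|\widehat{f_b}(\xi)|^2\,\EE|\widehat{g_c}(\xi)|^2\bigr)^{1/2},
\qquad
\phi(\xi)=\EE\,e^{2\pi i\,\xi\cdot(b-b^*)(c-c^*)}\geq0,
\]
where the dot is the real inner product. Plancherel's theorem and two
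applications of Cauchy--Schwarz give $\int M\phi^{1/4}\gtrapprox V$. We
also have $\int M\lessapprox V$ and $M\lessapprox V^2$. Hence
$\phi\gtrapprox1$ on a set $\Lambda\subset B(0,1/\delta)$ of area
$\gtrapprox1/V$.

\emph{Step 2: many small projections.}
Let $p=(c,b)$ and $p^*=(c^*,b^*)$. By independence,
\[
\phi(\xi)^2=\EE_{p,p^*}\left|\EE_{b',c'}\,
e^{2\pi i\,\xi\cdot((c-c^*)b'-(b-b^*)c')}\right|^2 .
\]
So the squared modulus has average $\gtrapprox1$ over $\Lambda$ for all
$(p,p^*)$ in a large event. As $\beta,\gamma>0$, we may assume that
$|b-b^*|\approx|c-c^*|\approx1$ on this event. Let $Z=(b-b^*)/(c-c^*)$ be
the slope of the line $\ell$ through $p$ and $p^*$. By
\eqref{eq:collision}, on the event we have
\begin{equation}\label{eq:small-projection}
Q(Z):=\PP_{b',c',b'',c''}\bigl\{|(b'-b'')-Z(c'-c'')|\leq\delta\bigr\}
\gtrapprox\delta^2|\Lambda|\gtrapprox\delta^\alpha .
\end{equation}
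Condition on this event, and then on a further large event that makes both
flags $(p,Z)$ and $(p^*,Z)$ uniform. By Lemma~\ref{lem:uniform}(a), the
joint entropies of the roundings of $b,c,b^*,c^*$ do not change.

\emph{Step 3: the slopes are spread out.}
Let $P,G,L,\beta_y$ refer to the flag $(p,Z)$, and let
$G^*(y)=H(Z_y\mid p_1^*)$. Then $P'\geq\beta+\gamma$ almost everywhere. Set
\[
\sigma=\inf_{0<y\leq1}\frac{\min\{G(y),G^*(y)\}}y .
\]
Given $p_1^*$ and $c_1$, the variables $Z_y$ and $b_y$ determine each
other, so $G^*(y)\geq\beta y$. Exchanging $b$ with $c$, and $p$ with $p^*$,
we obtain $\sigma\geq\max\{\beta,\gamma\}$.

The pair $(p_1^*,p_y)$ determines $Z_y$, and $(p_1^*,Z_y)$ determines
$\ell_y$. Therefore
\[
H(p_y\mid\ell_y)\geq H(p_y\mid Z_y,p_1^*)=P(y)-G^*(y).
\]
By Lemma~\ref{lem:L}, it follows that $G^*(y)\geq\int_0^y(P'-\beta_y)$.

Suppose that $1<\sigma<\min\{2,\beta+\gamma\}$, and put
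$\varepsilon=(\beta+\gamma-\sigma)/2$. Where $\beta_y\leq\varepsilon$, the
integrand is at least $\sigma+\varepsilon$. Elsewhere it is at least
$\cA(\varepsilon,\sigma)$, by Corollary~\ref{cor:frostman}. Thus
\[
G^*(y)\geq y\min\{\sigma+\varepsilon,\cA(\varepsilon,\sigma)\}
\]
for every $y$, and the same holds for $G$ by symmetry. By
Lemma~\ref{lem:gain}, this contradicts the definition of $\sigma$. Hence
$\sigma\geq\min\{2,\beta+\gamma\}$ whenever $\max\{\beta,\gamma\}>1$.

\emph{Step 4: Kaufman's argument.}
The variable $Z_y\sim F(0,0,y)$ is uniform with entropy at least
$\sigma y$. So $Z$ lies in any given disc of radius $r\geq\delta$ with
probability $\lessapprox r^\sigma$. Let $r$ be the maximum of $\delta$ and
the distance between $(c',b')$ and $(c'',b'')$. The inequality defining
$Q(Z)$ then holds with $Z$-probability $\lessapprox(\delta/r)^\sigma$.
Summing over dyadic $r\in[\delta,1]$,
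\[
\EE\,Q(Z)\lessapprox\sum_r r^{\beta+\gamma}(\delta/r)^\sigma
\lessapprox\delta^{\min\{\sigma,\beta+\gamma\}}.
\]
Comparison with \eqref{eq:small-projection} gives
$\alpha\geq\min\{\sigma,\beta+\gamma\}$. Both assertions follow from
Step~3.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:Lp}}\label{sec:proof}

\subsection{A density inequality}
Mann \cite{Mann} bounded the counting function of a sumset, at an integer
outside the sumset, in terms of the counting function of one summand and a
density of the other. The following is a continuous, weighted analogue. For
a function $f$, write $I_f(v)=\int_0^vf$.

\begin{lemma}\label{lem:density}
Let $a,b,c:[0,z_0]\to[0,2]$ be measurable. Suppose that $I_a(u)>0$ for all
$u>0$, and that
\begin{equation}\label{eq:abc}
2-a(u)\geq\cA\bigl(b(v),2-c(u+v)\bigr)
\end{equation}
for almost every $(u,v)$ with $u+v<z_0$. Then $I_c\geq I_b$. If also
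$I_b(v)\geq\kappa v$ for all $v$, where $\kappa>1$, then
\[
I_c(w)\geq I_a(w)+\kappa w
\]
for every $w$ in the essential support of $2-c$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cost}, \eqref{eq:abc} has three consequences:
\begin{align*}
a(u)>0&\ \Longrightarrow\ c(u+v)\geq b(v),\\
c(u+v)<2&\ \Longrightarrow\ a(u)+b(v)\leq2,\\
a(u)>0,\ b(v)>1&\ \Longrightarrow\ c(u+v)\geq\min\{2,a(u)+b(v)\}.
\end{align*}
For the first, note that $b>c$ makes the two arguments of $\cA$ positive
with sum greater than $2$, so that $\cA=2$.

Let $\cS$ be the essential support of $a$, and let $\cN$ be the essential
support of $2-c$ with $0$ adjoined. Both sets are closed and contain $0$.
Integrating the first two implications and using continuity, we get
\begin{align}
I_c(w)-I_c(u)&\geq I_b(w-u)
&&(u\in\cS,\ u\leq w),\label{eq:d1}\\
I_a(u)-I_a(u')&\leq2(u-u')-I_b(w-u')+I_b(w-u)
&&(w\in\cN,\ u'\leq u\leq w).\label{eq:d2}
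\end{align}
The case $u=0$ of \eqref{eq:d1} is the first assertion.

Now assume $I_b(v)\geq\kappa v$, and put $D(w)=I_c(w)-I_a(w)-\kappa w$. The
set $\{b\geq\kappa\}$ has positive measure in every neighborhood of $0$.
The third implication and continuity of translation therefore give
$c\geq\min\{2,a+\kappa\}$ almost everywhere on $\{a>0\}$. Differentiating
\eqref{eq:d1} gives $c\geq\kappa$ almost everywhere on $\cS$.
Differentiating \eqref{eq:d2} with $u=w$ gives $a\leq2-\kappa$ almost
everywhere on $\cN$. Consequently
\begin{equation}\label{eq:d3}
D'\geq0\quad\text{almost everywhere on }\cS\cap\cN.
\end{equation}

Fix $w_0\in\cN$. For each component of $[0,w_0]\setminus\cS$ that meets
$\cN$, let $u\in\cS$ be its left endpoint and let $w$ be the last point of
$\cN$ in its closure. Let $u'$ be the last point of $\cN$ in $[0,u]$. Then
$c=2$ almost everywhere on $[u',u]$, and $a=0$ almost everywhere on
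$[u,w]$. By \eqref{eq:d1} and \eqref{eq:d2},
\[
I_c(w)-I_c(u')\geq2(u-u')+I_b(w-u)\geq I_a(w)-I_a(u')+I_b(w-u').
\]
Hence $D(w)\geq D(u')$. These intervals $(u',w)$ are pairwise disjoint and
have their endpoints in $\cN$.

Add to this family all components of $[0,w_0]\setminus\cN$ that it does not
already cover. On each of them $c=2$ almost everywhere, so the increment of
$D$ is nonnegative by \eqref{eq:d2} with $u=w$. Apart from countably many
points, the rest of $[0,w_0]$ lies in $\cS\cap\cN$. Since $D$ is Lipschitz,
\eqref{eq:d3} gives $D(w_0)\geq D(0)=0$.
\end{proof}

\subsection{The estimate at a single scale}
By scaling, and by enlarging $K$, we may assume that $\mu$ is a probability
measure on the unit disc and that $K$ is an annulus centered at $0$. Under
$\PP$, let $X,Y,Z$ be independent, with $X$ and $Y$ distributed according
to $\mu$ and $Z$ equidistributed on $K$. As before, $\ell=(Z,Y-ZX)$.

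\begin{proposition}\label{prop:single}
If $1<q<q(s)$, then for every $\varepsilon>0$ and all sufficiently small
$\delta$,
\[
\sum_l\PP(\ell_1=l)^{q+1}\leq\delta^{4q-\varepsilon}.
\]
\end{proposition}

\begin{proof}
Suppose that this fails along a sequence. By dyadic pigeonholing, there is
a set of values $l$, each of probability $\approx\delta^{4-m}$, whose total
probability is $\approx\delta^\theta$, where
\[
qm-\theta>0 .
\]
Condition on the event that $\ell_1$ lies in this set, and then on a large
event that makes the flag uniform. Call the resulting measure $\mathbb Q$.
Thus $\mathbb Q\lessapprox\delta^{-\theta}\PP$. All entropies below refer
to $\mathbb Q$. Counting the values of $\ell_1$ gives
\begin{equation}\label{eq:lines}
H(\ell_1)\leq4-m-\theta.
\end{equation}

\emph{Step 1: the weights.}
Let $R(y)$ be the limit of the $\mathbb Q$-expectation of
$\log_\delta(\mu\times\mu)(\Delta)$, where $\Delta$ is the dyadic cube with
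center $p_y$. The functions
\begin{equation}\label{eq:monotone}
R(y)-P(y)\qquad\text{and}\qquad R(y)-H(X_y)-H(Y_y)
\end{equation}
are nonnegative and nondecreasing. Indeed, the first is the normalized
relative entropy of the law of $p_y$ under $\mathbb Q$ with respect to its
law under $\PP$. The second is the sum of the corresponding quantities for
$X_y$ and $Y_y$. Each such relative entropy is at most $\theta$, so the
limits exist along a subsequence by Helly's theorem. The same upper bound
for $(p_1,Z_1)$, and the Frostman condition, give
\begin{equation}\label{eq:weights}
\theta\geq R(1)+2-H(p_1,Z_1),\qquad R(y)\geq2sy.
\end{equation}
Replace $R$ on $(0,1]$ by its left-continuous version. All these properties
persist, and $R$ becomes lower semicontinuous.

Put $\Gamma(z)=2z-G(z)$. Since $H(p_1,Z_1)=P(1)+G(1)$, \eqref{eq:weights}
gives $\theta\geq\Gamma(1)$. Since $(p_1,Z_1)\sim(p_1,\ell_1)$, it follows
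from \eqref{eq:lines}, \eqref{eq:weights}, and Lemma~\ref{lem:L}(c) that
$m\leq2+L(0,1)-R(1)$.

\emph{Step 2: an extremal range of scales.}
For $0\leq x\leq y\leq1$, define
\[
\Phi(x,y)=q\bigl[2(y-x)+L(x,y)+2sx-R(y)\bigr]-\Gamma(y-x).
\]
This function is upper semicontinuous. It satisfies
$\Phi(0,1)\geq qm-\theta>0$ and $\Phi(y,y)\leq0$. Among its maximizers,
choose $(x_0,y_0)$ with $z_0=y_0-x_0$ minimal. Then $z_0>0$.

Take $\alpha$ from Proposition~\ref{prop:scales}, and define on $[0,z_0]$
\[
a(u)=2-\alpha(y_0-u),\qquad b(v)=\beta_{y_0}(x_0+v),\qquad
c(w)=2-\gamma(z_0-w).
\]
With $x=x_0+v$ and $z=z_0-u-v$, inequality \eqref{eq:alpha-lower} becomes
\eqref{eq:abc}. The comparison $\Phi(x_0,y_0)\geq\Phi(x_0+v,y_0)$ reads
\begin{equation}\label{eq:b-density}
I_b(v)\geq(2s-2)v+\frac{I_c(v)}q.
\end{equation}
By the minimality of $z_0$, the monotonicity of $R-P$, and
\eqref{eq:alpha-upper}, a dense set of $u>0$ satisfies
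\begin{align*}
0<\Phi(x_0,y_0)-\Phi(x_0,y_0-u)
&\leq q\bigl[2u-J(y_0)+J(y_0-u)\bigr]-I_c(u)\\
&\leq qI_a(u)-I_c(u).
\end{align*}
Therefore, for all $u>0$,
\begin{equation}\label{eq:a-density}
I_a(u)>0\qquad\text{and}\qquad I_a(u)\geq\frac{I_c(u)}q.
\end{equation}

\emph{Step 3: the contradiction.}
Let
\[
\chi=\inf_{0<v\leq z_0}\frac{I_c(v)}v\in[0,2],\qquad
\kappa=2s-2+\frac\chi q .
\]
By \eqref{eq:b-density}, $I_b(v)\geq\kappa v$. The first part of
Lemma~\ref{lem:density} gives $\chi\geq\kappa$. Using the first inequality
in \eqref{eq:q}, we obtain
\[
\chi\Big(1-\frac1q\Big)\geq2s-2>1-\frac1q .
\]
Thus $\chi>1$, and consequently $\kappa>1$.

The second part of the lemma now applies. With \eqref{eq:a-density}, it
gives $I_c(w)\geq(2s-2+2\chi/q)w$ on the essential support of $2-c$. Since
$c=2$ almost everywhere off that closed set,
\[
\chi\geq\min\Big\{2,\ 2s-2+\frac{2\chi}q\Big\}.
\]
The affine function $t\mapsto2s-2+2t/q-t$ is positive at $t=0$. It is also
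positive at $t=2$, by the second inequality in \eqref{eq:q}. This forces
$\chi=2$, so $\Gamma(z_0)=I_c(z_0)=2z_0$.

Finally, Lemma~\ref{lem:L}(d) and \eqref{eq:monotone} give
$2L(x_0,y_0)\leq R(y_0)-R(x_0)$. Hence
\[
\Phi(x_0,y_0)\leq q\Big[2z_0+2sx_0-\frac{R(x_0)+R(y_0)}2\Big]-2z_0
\leq\bigl(q(2-s)-2\bigr)z_0<0 .
\]
This contradicts $\Phi(x_0,y_0)\geq\Phi(0,1)>0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
Choose $q<q'<q(s)$. If $|Z'-Z|\leq\delta$, then
$\nu_Z(B(W,\delta))\leq\nu_{Z'}(B(W,2\delta))$. Averaging in $Z'$ gives,
for $Z\in K$,
\[
\delta^2\nu_Z(B(W,\delta))\lesssim\PP\{|\ell-(Z,W)|\leq3\delta\}.
\]
Let $\psi$ be a smooth probability density supported in the unit disc, and
let $\psi_j=4^j\psi(2^j\cdot)$. Put
$f_j(Z,W)=\nu_Z*(\psi_{j+1}-\psi_j)(W)$. Proposition~\ref{prop:single}
gives
\[
\|f_j\|_{L^{q'+1}(K\times\C)}\lesssim_\varepsilon2^{\varepsilon j}
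\qquad\text{for every }\varepsilon>0.
\]

We have $|\widehat{\nu_Z}(\xi)|=|\widehat\mu(\xi)||\widehat\mu(\bar Z\xi)|$.
By \eqref{eq:collision},
\[
\int_{|\xi|\leq2^i}|\widehat\mu(\xi)|^2\,d\xi\lesssim2^{i(2-s)},\qquad
\int_K|\widehat\mu(\bar Z\xi)|^2\,dZ\lesssim(1+|\xi|)^{-s}.
\]
A dyadic decomposition in $\xi$ yields
\[
\|f_j\|_{L^2(K\times\C)}^2\lesssim\sum_{i\geq0}2^{-2|i-j|}2^{i(2-2s)}
\lesssim2^{j(2-2s)}.
\]
Since $2\leq q+1<q'+1$, interpolation shows that $\|f_j\|_{q+1}$ decays
geometrically. Thus $\nu_Z*\psi_j$ converges in $L^{q+1}(K\times\C)$. For
almost every $Z$, its limit is the density of $\nu_Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the reduction of \cite{GILP}. Choose $s$ strictly between the stated
threshold and $\dimH(E)$. Then \eqref{eq:q} holds with $q=k$: its first
inequality says $s>\frac32-\frac1{2k}$, and this bound equals $5/4$ for
$k=2$ and is at most $2-\frac2k$ for $k\geq3$.

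By Frostman's lemma \cite[Theorem 8.8]{Mattila}, there is a nonzero
$s$-Frostman measure $\mu$ supported in $E$. Let $\mu_0,\mu_1$ be its
restrictions to two disjoint closed discs of positive mass. Let $\lambda$
be the image of $\mu_0\times\mu_1\times\mu^{k-1}$ under the shape map.

Suppose that two tuples $(x_i)$ and $(y_i)$ in the support of this product
have shapes within $\delta$ of each other. For every $Z$ within $\delta$ of
$(y_1-y_0)/(x_1-x_0)$,
\[
|(y_i-Zx_i)-(y_0-Zx_0)|\leq C\delta\qquad(1\leq i\leq k).
\]
For small $\delta$, all these $Z$ lie in a fixed annulus $K$. By Fubini's
theorem, H\"older's inequality, and Theorem~\ref{thm:Lp},
\[
\delta^2(\lambda\times\lambda)\{(\omega,\omega'):|\omega-\omega'|\leq\delta\}
\lesssim\int_K\int\nu_Z(B(W,2C\delta))^k\,d\nu_Z(W)\,dZ\lesssim\delta^{2k}.
\]
The mollifications of $\lambda$ are therefore bounded in
$L^2(\R^{2k-2})$. So $\lambda$ is a nonzero absolutely continuous measure
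carried by $S_k(E)$.
\end{proof}

\section{Obstructions from lattices and parallel lines}\label{sec:examples}

The first example is Falconer's lattice construction, which was used for
congruence classes in \cite{GILP,CIMP}. It completes the proof of
Corollary~\ref{cor:threshold}.

\begin{proposition}\label{prop:lattice}
If $k\geq2$ and $0<s<2-\frac2k$, there is a compact set $E\subset\C$ with
$\dimH(E)=s$ and $\mathcal L^{2k-2}(S_k(E))=0$.
\end{proposition}

\begin{proof}
Let $E$ be the set of points of $[0,1]^2$ lying within $n_j^{-2/s}$ of
$n_j^{-1}\mathbb Z[i]$ for every $j$. If the integers $n_j$ increase
rapidly enough, then $\dimH(E)=s$; see \cite{Falconer} or
\cite[Section 4]{GILP}.

Fix $\eta>0$ and write $n=n_j$. Up to translation, there are $O(n^{2k})$
lattice tuples near $[0,1]^2$. The shapes of tuples from $E$ with
$|x_1-x_0|\geq\eta$ are therefore covered by $O(n^{2k})$ balls of radius
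$O_\eta(n^{-2/s})$. Their total volume is $O_\eta(n^{2k-(4k-4)/s})$, which
tends to $0$. Now take the union over a sequence $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:sharp}
Let $1<s<2$, $q>q(s)$, and $K=\{1/2\leq|Z|\leq2\}$. Then \eqref{eq:Lp}
fails for some $s$-Frostman measure.
\end{proposition}

\begin{proof}
A probability density supported on a set of area $V$ has $(q+1)$st power
integral at least $V^{-q}$. We apply this to two families of measures
$\mu_n$, both of which are $s$-Frostman uniformly in $n$.

Suppose first that $q(2-s)>2$. Let $\delta=n^{-2/s}$, and let $\mu_n$ be
normalized area on the $\delta$-neighborhood of
$n^{-1}\mathbb Z[i]\cap[0,1]^2$. For $|Z-1|\leq\delta$, the support of
$\nu_Z$ has area $O(n^2\delta^2)=O(\delta^{2-s})$. The integral in
\eqref{eq:Lp} is therefore $\gtrsim\delta^{2-q(2-s)}$.

Otherwise $q(3-2s)>1$. Let $\delta=n^{-1/(s-1)}$, and let $\mu_n$ be
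normalized area on the $\delta$-neighborhood of
$[0,1]\times\{1/n,2/n,\ldots,1\}$. For $Z\in K$ with
$|\operatorname{Im}Z|\leq\delta$, the support of $\nu_Z$ is bounded and
lies in $n^2$ horizontal strips of width $O(\delta)$. Its area is
$O(\delta^{3-2s})$, and the integral is $\gtrsim\delta^{1-q(3-2s)}$.

In both cases the integral grows like a positive power of $n$. By
positivity, it is infinite for the $s$-Frostman measure
$\sum_jj^{-2}\mu_{2^j}$.
\end{proof}

For $q=2$, the second example shows that \eqref{eq:Lp} can fail whenever
$s<5/4$. It does not produce a set with a null set of triangle shapes, and
the question whether $s_2=1$ remains open.

\end{document}
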